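\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\DeclareMathOperator{\Card}{Card}
\newcommand\LL{\mathcal{L}}
\newcommand\VV{\mathcal{V}}
\newcommand\R{\mathbb{R}}
\title{Ground states and tree sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that tree sets arise as the solutions of a variational problem.
Prescribe the frequencies of $k$ words, and maximize the integral of a
Lipschitz function among the shift-invariant measures having these
frequencies. Our main result holds for an open and dense set of functions,
and for all values of the frequencies at once. The maximizing measure is
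unique, it does not move when the function is perturbed, and it is carried
by finitely many minimal eventually dendric shifts, whose complexities
$k_in+c_i$ satisfy $\sum(k_i+1)\le k+1$. Conversely, every measure of this
form is maximizing, for a suitable choice of the words, for an open set of
functions. The case $k=0$ is the theorem of Contreras for the full shift.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper connects tree sets with ergodic optimization.
Tree sets, also called dendric sets, were introduced by Berth\'e,
De Felice, Dolce, Leroy, Perrin, Reutenauer and Rindone~\cite{Acyclic,FIB}
as a common generalization of Sturmian sets and regular interval exchange
sets. It is proved in~\cite{FIB} that, among uniformly recurrent sets, they
are characterized by an algebraic condition, the finite index basis
property. Dolce and Perrin~\cite{DolcePerrin} obtained a class closed under
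conjugacy, that of eventually dendric sets, by imposing the tree condition
only on long words. We characterize this class by a variational condition
in which neither extension graphs nor free groups appear.

Consider the shift-invariant probability measures which maximize the
integral of a Lipschitz function $f$. Yuan and Hunt~\cite{YuanHunt} proved
that only a periodic orbit can be the maximizing measure for an open set of
functions. Contreras~\cite{Contreras} proved that, for an open and dense
set of functions, the maximizing measure is indeed a periodic orbit.

Suppose now that the frequencies of $k$ given words are prescribed, as one
prescribes the composition of an alloy. We call the solutions of this
constrained problem ground states. A single periodic orbit is in general no
longer admissible, and one may ask what replaces it. In special models with
one parameter the answer is known to be Sturmian. This is the case for the
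convex lattice gases of Hubbard~\cite{Hubbard} and for the family of
trigonometric functions studied by Bousch~\cite{Bousch}. The general
constrained problem was formulated by Garibaldi and
Lopes~\cite{GaribaldiLopes}, who proved generic uniqueness for a fixed value
of the constraint. It was studied further in~\cite{MotonagaShinoda}, for
generic continuous functions, and in~\cite{GuoMcGoff}. Bochi~\cite{Bochi}
asks whether the low complexity observed in Bousch's example is typical. We
know of no earlier description of the supports of constrained ground states
of generic Lipschitz functions.

Our main result is such a description (Theorem~\ref{theoremMain}, which we
call the Ground State Theorem). For $f$ in an open and dense set, and for
every value of the $k$ frequencies, the ground state is unique and is a
locally constant function of $f$. Its support is a finite union of
uniformly recurrent eventually dendric sets, with complexities $k_in+c_i$
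for large $n$, and
\[
\sum_i(k_i+1)\le k+1 .
\]
We call the left-hand side the rank of the support. For $k=0$, we obtain a
new proof of the theorem of Contreras for the full shift. For $k=1$, the
only aperiodic supports are quasi-Sturmian, with no convexity hypothesis on
$f$.

We also prove a converse (Theorem~\ref{theoremStable}, the Stability
Theorem). A measure is a ground state for an open set of functions, under
at most $k$ constraints, if and only if its support is eventually dendric
of rank at most $k+1$. Thus the conclusion of the main result cannot be
improved. As Table~\ref{tableSets} shows, stability is not determined by the
complexity.

\begin{table}[hbt]
\centering
\begin{tabular}{|l|c|c|}\hline
support&complexity&constraints needed for stability\\ \hline
periodic orbit&bounded&$0$\\ \hline
Fibonacci set&$n+1$&$1$\\ \hline
Tribonacci set&$2n+1$&$2$\\ \hline
Chacon set&$2n+1$&no finite number suffices\\ \hline
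\end{tabular}
\caption{Stability of four classical examples.}\label{tableSets}
\end{table}

The proof rests on a combinatorial criterion (Theorem~\ref{theoremRectangle},
the Rectangle Theorem). The support of an invariant measure is eventually
dendric as soon as it avoids one pattern of four words, with contexts of
any fixed length. This pattern can be destroyed at all large scales by a
single small Lipschitz perturbation.

Several ingredients come from earlier work. The description of invariant
measures by flows on de Bruijn graphs is used in ergodic optimization by
Bochi and Zhang~\cite{BochiZhang}. Like Contreras, we first make the entropy
small. Our argument for this step follows the strategy of
Morris~\cite{Morris} and uses a counting idea of Bressaud and
Quas~\cite{BressaudQuas}. The proof of the Stability Theorem is a
quantitative form of the fact that an invariant measure on a minimal
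dendric shift is determined by the frequencies of the
letters~\cite{Dimension}. In the Sturmian case, a closely related statement
on Lipschitz coboundaries appears in~\cite{HJXZ}.

Our constraints are always frequencies of words. We do not treat
constraints given by arbitrary Lipschitz functions, nor probabilistic
notions of genericity.

Section~\ref{sectionPrelim} introduces flows and gives a necessary
condition for a measure to be a ground state. Section~\ref{sectionRect}
contains the Rectangle Theorem and the definition of the rank. In
Section~\ref{sectionGround} we state the Ground State Theorem, derive its
corollaries and its converse, and finally prove it.

\section{Preliminaries}\label{sectionPrelim}

We fix here the notation for words, measures and flows. We then define
ground states and prove the only property of them needed for the main
result.

\subsection{Words}

Let $A$ be a finite alphabet with at least two letters, and let
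$\varepsilon$ be the empty word. We write $x_{[n]}$ for the prefix of length
$n$ of a finite or infinite word $x$.

Let $S\subset A^*$ be factorial and biextendable. A word $w\in S$ is
\emph{left-special} if $aw\in S$ for at least two letters $a$. The
definition of \emph{right-special} is symmetric, and a word with both
properties is \emph{bispecial}. The \emph{complexity} of $S$ is
$p_S(n)=\Card(S\cap A^n)$. If there are at most $Q$ right-special words of
length $n$, then
\begin{equation}\label{eqGrowth}
p_S(n+1)-p_S(n)\le Q\Card(A).
\end{equation}

The \emph{extension graph} of $w\in S$ is the bipartite graph having a left
vertex $a$ when $aw\in S$, a right vertex $b$ when $wb\in S$, and an edge
$(a,b)$ when $awb\in S$. The word $w$ is \emph{ordinary} if some edge meets
all the others. The graph is then a tree. A word which is not bispecial is
ordinary.

The set $S$ is a \emph{tree set} if all extension graphs are trees. It is
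\emph{eventually dendric} if this holds for all long enough words. It is
\emph{recurrent} if for all $u,w\in S$ some word $uvw$ is in $S$, and
\emph{uniformly recurrent} if each of its words is a factor of all its long
enough words. We shall use the following result of~\cite{DolcePerrin}.

\begin{theorem}[Dolce and Perrin]\label{theoremDP}
A recurrent eventually dendric set is uniformly recurrent.
\end{theorem}

\begin{example}\label{exampleSets}
The Fibonacci set, generated by the morphism $a\mapsto ab$, $b\mapsto a$,
and the Tribonacci set, generated by $a\mapsto ab$, $b\mapsto ac$,
$c\mapsto a$, are tree sets~\cite{FIB}. The Chacon set is generated by
$a\mapsto aabc$, $b\mapsto bc$, $c\mapsto abc$. It has complexity $2n+1$
but is not eventually dendric~\cite{DolcePerrin}.
\end{example}

\subsection{Measures and flows}

By a \emph{measure} we mean a shift-invariant Borel probability measure
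$\mu$ on $A^{\mathbb N}$. We write $\mu(w)$ for the measure of the cylinder
of $w$. Thus measures correspond to the nonnegative functions on $A^*$ such
that $\mu(\varepsilon)=1$ and $\mu(w)=\sum_a\mu(aw)=\sum_a\mu(wa)$. The
\emph{support} of $\mu$ is the set of words $w$ with $\mu(w)>0$. It is
factorial and biextendable. A set of this form is called \emph{a support}.

A \emph{flow of order} $n\ge1$ is a function $z:A^n\to\R$, of arbitrary
sign, such that
\[
\sum_{a\in A}z(av)=\sum_{a\in A}z(va)\qquad(v\in A^{n-1}).
\]
We extend $z$ to shorter words by $z(u)=\sum_vz(uv)=\sum_vz(vu)$, where
$|uv|=n$. For $1\le m\le n$, the values on $A^m$ form a flow denoted by
$z|_m$. In the same way, a measure $\mu$ defines flows $\mu|_m$ of all
orders. We set $\|z\|=\sum_{w\in A^n}|z(w)|$. We say that $z$ is a flow
\emph{on} $S$ if it vanishes on $A^n\setminus S$.

The \emph{Rauzy graph} $\Gamma_n(S)$ has $S\cap A^{n-1}$ as vertices and
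$S\cap A^n$ as edges, each edge going from its prefix to its suffix. The
flows of order $n$ on $S$ form the cycle space of this graph. For a word
$u$, we let $\langle u\rangle_n:A^n\to\mathbb N$ count the occurrences in
$u$ of each word of length $n$. A directed path with $t$ edges spells a
word $u$ of length $n-1+t$, and $\langle u\rangle_n$ counts its edges. The
word $u$ need not be in $S$, but its factors of length at most $n$ are.

\subsection{Ground states}

Fix $0<\theta<1$. For $f:A^{\mathbb N}\to\R$, let $[f]$ be the least
constant such that $|f(x)-f(y)|\le[f]\theta^n$ whenever $n\ge0$ and
$x_{[n]}=y_{[n]}$. The functions with $[f]<\infty$ form the Banach space
$\LL$ of \emph{Lipschitz functions}, with norm $\|f\|=\sup|f|+[f]$.

Let $W$ be a set of $k\ge0$ nonempty words. The \emph{frequency vector} of a
measure $\mu$ is $(\mu(w))_{w\in W}$. A vector is \emph{admissible} if it is
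the frequency vector of some measure. A measure $\mu$ is a \emph{ground
state} of $f$, with respect to $W$, if $\int f\,d\mu\ge\int f\,d\eta$ for
every measure $\eta$ with the same frequency vector. By compactness, there
is a ground state for each admissible vector.

Set $d=k+1$, and let $r\ge1$ bound the lengths of the words of $W$. For a
flow $z$ of order at least $r$, let
\[
\pi(z)=(z(w))_{w\in W\cup\{\varepsilon\}}\in\R^d .
\]
We say that $z$ is \emph{null} if $\pi(z)=0$.

Fix an infinite word $o$. For $f\in\LL$ and a flow $z$ of order $n$, set
$f(z)=\sum_{w\in A^n}z(w)f(wo)$. For $0\le m\le n$, we have
\begin{equation}\label{eqTrunc}
|f(z)-f(z|_m)|\le[f]\,\theta^m\|z\|,
\end{equation}
where $f(z|_0)=z(\varepsilon)f(o)$. Moreover $f(\mu|_n)$ tends to
$\int f\,d\mu$.

The next statement says that a ground state cannot be improved by a null
flow, up to an error coming from the longer words.

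\begin{proposition}\label{propositionFirstOrder}
Let $S$ be the support of a ground state $\mu$ of $f$. Let $z$ be a null
flow of order $N\ge r$ which is nonnegative outside $S$. Then
\[
f(z)\le\frac{2[f]}{(1-\theta)^2}\,\theta^N\|z\| .
\]
\end{proposition}

\begin{proof}
Let $z^-$ be the negative part of $z$ on $A^N$. After scaling $z$, we may
assume that $z^-(w)=q(w)\mu(w)$ with $0\le q(w)\le1$. For $|u|\ge N$, set
\[
\sigma(u)=\mu(u)\prod(1-q(w)),
\]
the product being taken over all occurrences in $u$ of words $w$ of length
$N$. Then $\sum_a\sigma(au)\le\sigma(u)$ and $\sum_b\sigma(ub)\le\sigma(u)$.

We build a measure $\eta\ge\sigma$, starting from $\eta|_N=\mu|_N+z$.
Assume that the flow $\eta|_m\ge\sigma$ is defined, and let $v\in A^{m-1}$.
The numbers
\[
\rho(a)=\eta(av)-\sum_b\sigma(avb),\qquad
\rho'(b)=\eta(vb)-\sum_a\sigma(avb)
\]
are nonnegative, and both families have the same sum $s$. Set
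$\eta(avb)=\sigma(avb)+\rho(a)\rho'(b)/s$, omitting the last term if $s=0$.
This is a flow of order $m+1$ which extends $\eta|_m$ and dominates
$\sigma$.

Since $z$ is null, $\eta$ is a measure with the same frequency vector as
$\mu$, and $\sum z^-=\|z\|/2$. For $m\ge N$, the invariance of $\mu$ gives
\[
\sum_{u\in A^m}(\mu(u)-\sigma(u))\le(m-N+1)\|z\|/2 .
\]
Both $\mu|_m$ and $\eta|_m$ dominate $\sigma$ and have sum $1$. Hence
$\|(\eta-\mu)|_m\|\le(m-N+1)\|z\|$. Applying~\eqref{eqTrunc} to consecutive
orders, we obtain
\[
0\ge\int f\,d(\eta-\mu)\ge f(z)-[f]\,\|z\|\sum_{m\ge N}(m-N+2)\theta^m ,
\]
and the last sum is at most $2\theta^N/(1-\theta)^2$.
\end{proof}

\section{Rectangles}\label{sectionRect}

This section is combinatorial. We give a criterion for a support to be
eventually dendric, and we then describe the supports which satisfy it.

\subsection{The Rectangle Theorem}

Let $D\ge1$. A \emph{rectangle of depth $D$ at $w$} in a set $S$ consists of
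words $x,x',y,y'\in A^D$ such that $x,x'$ end with different letters, $y,y'$
begin with different letters, and
\[
xwy,\quad xwy',\quad x'wy,\quad x'wy'\ \in S .
\]
A rectangle of depth $1$ is a cycle of length $4$ in the extension graph.
The absence of rectangles becomes a weaker condition when $D$ grows.

\begin{example}
In the Chacon set, the extension graph of $abc$ has the edges
$\{a,c\}\times\{a,b\}$. Thus there is a rectangle of depth $1$ at $abc$.
\end{example}

We call the following result the Rectangle Theorem. No bound on the
complexity is assumed.

\begin{theorem}\label{theoremRectangle}
Let $S$ be a support having no rectangle of depth $D$ at any word of length
at least $n_0$. Set $Q=\Card(A)^{n_0+3D}$.
\begin{enumerate}
\item[\rm(i)] For each length, $S$ has at most $Q$ left-special words and
at most $Q$ right-special words.
\item[\rm(ii)] Every long enough word of $S$ is ordinary. In particular,
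$S$ is eventually dendric.
\item[\rm(iii)] The lengths of the bispecial words form a finite union of
increasing sequences, each of which is finite or has gaps tending to
infinity.
\end{enumerate}
\end{theorem}

We keep these hypotheses in the next two lemmas. Let $\Omega$ be the set of
infinite words all of whose prefixes are left-special. A finite word is
\emph{left-persistent} if it is a prefix of an element of $\Omega$.
Symmetrically, a word is \emph{right-persistent} if it is a suffix of a
left-infinite word all of whose suffixes are right-special.

\begin{lemma}\label{lemmaPersistent}
There are at most $Q$ left-special words of each length, and $\Omega$ is
finite. Every long enough left-special word becomes left-persistent when
its last $D$ letters are erased. The symmetric statements also hold.
\end{lemma}

\begin{proof}
For $x,x'\in A^D$ ending with different letters, let $P(x,x')$ be the set of
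words $w$ such that $xw,x'w\in S$. These sets are prefix-closed, and their
union is the set of left-special words.

Let $|w|\ge n_0$. Since there is no rectangle at $w$, all words $y\in A^D$
with $wy\in P(x,x')$ begin with the same letter. Hence two words of
$P(x,x')$, of length at least $n$ and with the same prefix $v$ of length
$n_0$, agree on their first $n-D$ letters. Thus $P(x,x')$ has at most
$\Card(A)^{n_0+D}$ words of each length. This gives the bound $Q$, and
consequently $\Card(\Omega)\le Q$.

If infinitely many words of $P(x,x')$ begin with $v$, then these words,
deprived of their last $D$ letters, are prefixes of a single element of
$\Omega$. As there are finitely many triples $(x,x',v)$, this covers all but
finitely many left-special words.
\end{proof}

The next lemma is the place where we use that $S$ is a support.

\begin{lemma}\label{lemmaAperiodic}
No element of $\Omega$ is periodic.
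\end{lemma}

\begin{proof}
Let $\mu$ be a measure with support $S$, and suppose that
$\omega=ttt\cdots$ is in $\Omega$. Let $x'$ be the suffix of length $D$ of a
large power of $t$. Since all prefixes of $\omega$ are left-special, there
is an $x\in A^D$, whose last letter differs from that of $x'$, such that all
prefixes of $x\omega$ are in $S$.

The point $x\omega$ is not periodic. By the Poincar\'e recurrence theorem it
has measure zero, although every cylinder containing it has positive
measure. Hence there are arbitrarily long prefixes $w$ of $\omega$ for which
some $y\in A^D$ satisfies $xwy\in S$ and does not begin with the letter
following $w$ in $\omega$.

Choose two such prefixes $w,\tilde w$ with the same word $y$, with lengths
congruent modulo $|t|$, and with $n_0\le|w|\le|\tilde w|-D$. Let $y'$ be the
word of length $D$ following $w$ in $\omega$. Then $xwy'$ and $x'wy'$ are
factors of $x\omega$, and $x'wy$ is a suffix of $\tilde wy$. Together with
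$xwy$, they form a rectangle at $w$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremRectangle}]
Assertion (i) is contained in Lemma~\ref{lemmaPersistent}.

For $\omega\in\Omega$, the set of $x\in A^D$ such that $x\omega_{[n]}\in S$
decreases with $n$, and so is eventually constant. Therefore, for every long
left-persistent word $w$, there is a $y_0\in A^D$ such that $wy_0$ is
left-persistent and $xwy_0\in S$ whenever $x\in A^D$ and $xw\in S$. Let
$b_0$ be the first letter of $y_0$. For a long right-persistent word, we
define symmetrically a word $x_0$ and its last letter $a_0$.

Suppose that a long word $w$ is persistent on both sides. If $awb\in S$ with
$a\ne a_0$ and $b\ne b_0$, extend $awb$ to a word $xwy\in S$ with
$|x|=|y|=D$. Then $x,x_0,y,y_0$ form a rectangle, which is excluded. We have
shown that
\begin{equation}\label{eqOrdinary}
\text{$w$ is ordinary, and $wb$ is left-special only for $b=b_0$.}
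\end{equation}

Call a bispecial word \emph{bad} if it is not persistent on both sides. We
claim that there are finitely many bad words. Let $w$ be a long bispecial
word which is not left-persistent, and let $w'$ be its longest
left-persistent prefix. By Lemma~\ref{lemmaPersistent}, we have
$1\le|w|-|w'|\le D$. The word $w'$ has two left-special extensions by one
letter on the right: a persistent one, and the one which is a prefix of $w$.
Thus $w'$ is bispecial and, by~\eqref{eqOrdinary}, it is not
right-persistent. Symmetrically, a long bispecial word which is not
right-persistent has a suffix, shorter by at least $1$ and at most $D$,
which is bispecial and not left-persistent.

Starting from a long enough bad word and alternating the two operations, we
obtain left-persistent words $w_0,\ldots,w_Q$. Each $w_{i+1}$ occurs in
$w_i$ after at least $1$ and at most $D$ letters, and
$|w_{i+1}|\ge|w_i|-2D$. Two of these words are prefixes of the same
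$\omega\in\Omega$. So $\omega$ has a prefix of length at least $|w_Q|$ with
a period at most $QD$. If there were infinitely many bad words, some element
of the finite set $\Omega$ would be periodic, contrary to
Lemma~\ref{lemmaAperiodic}. This proves the claim, and (ii) follows
from~\eqref{eqOrdinary}.

By the claim, every long bispecial word is a prefix of some
$\omega\in\Omega$ and a suffix of one of finitely many left-infinite words
$\omega'$. If two bispecial words $w,w'$ with $|w|<|w'|$ correspond to the
same pair $(\omega,\omega')$, then $w$ is both a prefix and a suffix of
$w'$. Thus $|w'|-|w|$ is a period of $w'$. Since $\omega$ is not periodic,
the least period of $\omega_{[n]}$ tends to infinity. This proves (iii).
\end{proof}

\subsection{The rank of a support}

Let $S$ be an eventually dendric support. It has no rectangle of depth $1$
at long words, so Theorem~\ref{theoremRectangle} applies to it.

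A function on the edges of a tree is zero if its sum at each vertex is zero.
Hence, for large $n$, the map $z\mapsto z|_n$ is injective on the flows of
order $n+1$ on $S$. The dimension of the space of flows of order $n$ on $S$
is therefore eventually constant. Its final value is called the \emph{rank}
of $S$.

\begin{proposition}\label{propositionRank}
An eventually dendric support $S$ is the union of finitely many distinct
uniformly recurrent eventually dendric sets $S_i$. One has
$p_{S_i}(n)=k_in+c_i$ for large $n$, and the rank of $S$ is
$\sum_i(k_i+1)$.
\end{proposition}

\begin{proof}
Let $\mu$ have support $S$. Almost every ergodic component of $\mu$ has a
support contained in $S$, and $S$ is the union of these supports. Each of
them is recurrent. It is eventually dendric by
Theorem~\ref{theoremRectangle}, and thus uniformly recurrent by
Theorem~\ref{theoremDP}.

Two distinct uniformly recurrent sets have a finite intersection, so their
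Rauzy graphs of large order are disjoint. The number of these supports $S_i$
is therefore at most the rank of $S$, and this rank is the sum of their
ranks. Finally $\Gamma_n(S_i)$ is connected, so its cycle space has
dimension $p_{S_i}(n)-p_{S_i}(n-1)+1$. For large $n$, this number is a
constant $k_i+1$.
\end{proof}

\section{Generic ground states}\label{sectionGround}

We now state the main result and draw its consequences. Its proof is given
in Section~\ref{sectionProof} and does not depend on them.

\subsection{The Ground State Theorem}

\begin{theorem}\label{theoremMain}
Let $W$ be a set of $k$ nonempty words. There is an open and dense set
$\mathcal O_W\subset\LL$ such that every $f\in\mathcal O_W$ has a
neighborhood $\VV$ with the following property. For every admissible vector
$\nu$, there is a measure $\mu_\nu$ such that
\begin{enumerate}
\item[\rm(i)] for each $g\in\VV$, the measure $\mu_\nu$ is the unique ground
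state of $g$ with frequency vector $\nu$,
\item[\rm(ii)] the support of $\mu_\nu$ is eventually dendric of rank at
most $k+1$.
\end{enumerate}
\end{theorem}

Note that $\VV$ does not depend on $\nu$, and that no arithmetic condition
is imposed on $\nu$.

A uniformly recurrent set of bounded complexity is the set of factors of a
periodic orbit. One of complexity $n+c$ for large $n$ is called
\emph{quasi-Sturmian}. Thus Proposition~\ref{propositionRank} gives the
following special cases, the first of which is due to
Contreras~\cite{Contreras}.

\begin{corollary}
Let $f\in\mathcal O_W$. If $W$ is empty, the ground state of $f$ is carried
by a periodic orbit. If $W$ has one element, every ground state of $f$ is
carried by at most two periodic orbits or has a quasi-Sturmian support.
\end{corollary}

The next corollary concerns the problem without constraints.

\begin{corollary}
There is a dense $G_\delta$ set of functions $f\in\LL$ such that, for every
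locally constant function $g$, every measure maximizing the integral of
$f+g$ has an eventually dendric support.
\end{corollary}

\begin{proof}
Take $f\in\bigcap_n\mathcal O_{A^n}$. If $g$ depends on the first $n$
letters, a measure maximizing the integral of $f+g$ is a ground state of $f$
with respect to $A^n$.
\end{proof}

Shifts of finite type are also covered by Theorem~\ref{theoremMain}: one
adds the forbidden words to $W$ and gives them frequency zero. The proof
bounds the rank of the support $S$ by $1+\Card(W\cap S)$, so these words do
not weaken the conclusion.

\subsection{A converse of the Ground State Theorem}

A measure is \emph{stable} with respect to $W$ if it is a ground state of
all functions in some nonempty open subset of $\LL$. We call the following
result the Stability Theorem.

\begin{theorem}\label{theoremStable}
A measure is stable with respect to some set of at most $k$ words if and
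only if its support is eventually dendric of rank at most $k+1$.
\end{theorem}

\begin{proof}
The condition is necessary by Theorem~\ref{theoremMain}, since every
nonempty open set meets $\mathcal O_W$.

Conversely, let $\mu$ have an eventually dendric support $S$ of rank at most
$k+1$. Choose $n$ such that all words of length at least $n-1$ have a tree
as extension graph, and the flows of order $n$ on $S$ form a space of
dimension at most $k+1$. The linear form $z\mapsto z(\varepsilon)$ is
nonzero on this space. Hence there is a set $W\subset A^n$ of at most $k$
words for which $\pi$ is injective on it.

Let $\eta$ be a measure with the same frequency vector as $\mu$. Set
\[
\xi=\eta-\mu,\qquad e_m=\sum_{u\in A^m\setminus S}\eta(u).
\]
We shall prove that
\begin{equation}\label{eqLock}
\sum_{m\ge1}\theta^m\,\|\xi|_m\|\le C\sum_{m\ge1}\theta^me_m ,
\end{equation}
where $C$ denotes, here and below, various constants independent of $\eta$.

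By the choice of $W$, the map $z\mapsto\sum_{u\in A^n\setminus S}|z(u)|$ is
a norm on the null flows of order $n$. Thus $\|\xi|_m\|\le Ce_n$ for
$m\le n$. For $m\ge n$, let $\alpha_m$ be the maximum and $\beta_m$ the sum
of the numbers $|\xi(u)|$ for $u\in S\cap A^m$. Then
$\|\xi|_m\|=\beta_m+e_m$.

Let $w\in S\cap A^{m-1}$, and label each edge $(a,b)$ of its extension graph
by $\xi(awb)$. The sum of the labels at a left vertex $a$ is
\begin{equation}\label{eqVertex}
\xi(aw)-\sum_{b:\ awb\notin S}\eta(awb),
\end{equation}
and there is a similar formula at a right vertex. Since the graph is a tree,
the label of an edge is a signed sum of the vertex sums on one side of this
edge. If $w$ is not bispecial, one of the two sides is a single vertex.
Therefore
\[
\alpha_{m+1}\le\gamma_m(\alpha_m+e_{m+1}),
\]
where $\gamma_m=2\Card(A)$ if there is a bispecial word of length $m-1$, and
$\gamma_m=1$ otherwise. By Theorem~\ref{theoremRectangle}(iii), we have
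$\gamma_j\cdots\gamma_{m-1}\le C\theta^{-(m-j)/2}$ for all $j\le m$. Hence
$\alpha_m\le C\sum_{j=n}^m\theta^{-(m-j)/2}e_j$, which gives
\[
\sum_{m\ge n}\theta^m\alpha_m\le C\sum_{m\ge n}\theta^me_m .
\]

If $w$ is not right-special, the label of $(a,b)$ is equal
to~\eqref{eqVertex}. The number of right-special words of each length is
bounded, by Theorem~\ref{theoremRectangle}(i). Thus
$\beta_{m+1}\le\beta_m+e_{m+1}+C\alpha_{m+1}$, and so
$\beta_m\le C\sum_{j=n}^m(e_j+\alpha_j)$. Multiplying by $\theta^m$ and
summing, we obtain~\eqref{eqLock}.

Let $f(x)=-\sum\theta^m$, where the sum runs over the $m\ge1$ such that
$x_{[m]}\notin S$. Then $f\in\LL$ and $\int f\,d\xi=-\sum\theta^me_m$. For
$h\in\LL$, Equations~\eqref{eqTrunc} and~\eqref{eqLock} give
\[
\Bigl|\int h\,d\xi\Bigr|\le[h]\sum_{m\ge0}\theta^m\|\xi|_{m+1}\|
\le C[h]\sum_{m\ge1}\theta^me_m .
\]
So $\mu$ is a ground state of $f+h$ as soon as $C[h]\le1$.
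\end{proof}

\begin{example}
For a uniformly recurrent tree set on $k+1$ letters, the proof works with
$n=1$. Every invariant measure of the corresponding shift is thus stable
when the frequencies of $k$ letters are prescribed. Since the complexity is
$kn+1$, fewer constraints never suffice. This applies to the Fibonacci set,
to the Tribonacci set and to regular interval exchange sets.
\end{example}

\begin{example}
The Chacon set is not eventually dendric (Example~\ref{exampleSets}). Hence,
whatever the finite set $W$, the functions having the Chacon measure as a
ground state form a nowhere dense set.
\end{example}

\subsection{Proof of the Ground State Theorem}\label{sectionProof}

Fix $W$ and an open ball $\VV_0\subset\LL$. We shall shrink $\VV_0$ three
times. The first step makes the entropy of the ground states small, the
second removes the rectangles, and the third removes the null flows.

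All open sets below are nonempty and contained in $\VV_0$. A
\emph{$\VV$-support} is the support of a ground state of some $f\in\VV$,
with any frequency vector. We denote by $U(\VV)$ the union of all
$\VV$-supports. By Proposition~\ref{propositionFirstOrder}, there is a
constant $K$ such that
\begin{equation}\label{eqK}
f(z)\le K\theta^N\|z\|
\end{equation}
whenever $f\in\VV_0$ and $z$ is a null flow of order $N\ge r$ which is
nonnegative outside the support of a ground state of $f$.

We use perturbations of the form
\begin{equation}\label{eqPerturb}
x\longmapsto\tau\sum_{n\ge1}\theta^nc_n(x_{[n]}),\qquad c_n:A^n\to[-1,1].
\end{equation}
Their norm is at most $3\tau/(1-\theta)$. Given $f$ in an open set $\VV$, we
always choose $\tau>0$ so that adding any of them to $f$ gives an element of
$\VV$.

\subsubsection{Small entropy}

\begin{proposition}\label{propositionEntropy}
For every $\lambda>0$ there is an open set $\VV_1$ such that
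$\Card(U(\VV_1)\cap A^n)\le e^{\lambda n}$ for all large $n$.
\end{proposition}

\begin{proof}
Choose $\delta>0$ with $2\delta<\log(1/\theta)$ and $(2d+3)\delta<\lambda$.
Write $H_S(N)=\frac1N\log p_S(N)$. For an even integer $N=2n$, set
$\ell=\lceil e^{\delta N}\rceil$ and $L=2\ell N$. We claim that, given an
open set $\VV$, for every large enough even $N$ there is an open set
$\VV'\subset\VV$ such that all $\VV'$-supports $S$ satisfy
\begin{equation}\label{eqDrop}
H_S(\ell N)\le\max\bigl((2d+3)\delta,\ H_S(N)-\delta/2\bigr).
\end{equation}

Let $f\in\VV$. Consider the flows of order $N$ with nonnegative integer
values and norm at most $L$. The map $\pi$ takes at most $(L+1)^d$ values on
them. For each value $s$, choose such a flow $z_s$ with $\pi(z_s)=s$ and
$f(z_s)$ maximal. Let $G$ be the set of $w\in A^n$ such that $z_s(w)>0$ for
some $s$. Then $\Card(G)\le(L+1)^{d+1}$. Define $f'(x)=f(x)$ if
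$x_{[n]}\in G$, and $f'(x)=f(x)-\tau\theta^n$ otherwise. Let $\VV'$ be the
set of $g\in\VV$ with $\|g-f'\|<\tau\theta^n/(4L)$.

Let $S$ be the support of a ground state of $g\in\VV'$. Let $z$ count the
edges of a closed directed path of length at most $L$ in $\Gamma_N(S)$, and
set $s=\pi(z)$. Suppose that $z(w)>0$ for some $w\in A^n\setminus G$. Then
$f'(z_s-z)\ge\tau\theta^n$, and~\eqref{eqK} yields
\[
\tau\theta^n/2\le g(z_s-z)\le2KL\theta^{2n}.
\]
This is false for large $n$, because $e^{2\delta}\theta<1$. Consequently the
set $B$ of edges lying on such closed paths is contained in $GG$, and
$\Card(B)\le(L+1)^{2d+2}$.

Cut each word of $S\cap A^{\ell N}$ into $\ell$ blocks of length $N$. A
block outside $B$ cannot appear twice in one word. Two blocks outside $B$
cannot appear in one order in a word and in the opposite order in another.
Indeed, in both cases they would lie on a closed path of length at most $L$.
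A word is thus determined by the positions and values of its blocks in $B$,
together with the unordered set of its other blocks. Using
$\binom pj\le p^j/j!\le e^\ell(p/\ell)^j$, we find
\[
p_S(\ell N)\le\sum_{j=0}^\ell\binom\ell j\Card(B)^{\ell-j}\binom{p_S(N)}j
\le e^\ell\bigl(\Card(B)+p_S(N)/\ell\bigr)^\ell .
\]
Since $\log(L+1)=\delta N+o(N)$, this proves~\eqref{eqDrop} for large $N$.

We have $H_S(N)\le\log\Card(A)$, and $H_S(N')\le H_S(N)$ when $N$ divides
$N'$. Apply the claim $\lceil2\delta^{-1}\log\Card(A)\rceil$ times, taking
each new $N$ to be a multiple of the preceding $\ell N$. We obtain an open
set $\VV_1$ and an integer $m$ such that $H_S(m)\le(2d+3)\delta$ for all
$\VV_1$-supports $S$. There are finitely many possibilities for $S\cap A^m$.
Cutting words into blocks of length $m$, we conclude that
$\Card(U(\VV_1)\cap A^n)=O(e^{(2d+3)\delta n})$.
\end{proof}

\subsubsection{Removing rectangles}

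The following lemma, which will be used twice, excludes a sparse family of
flows at all scales simultaneously.

\begin{lemma}\label{lemmaAvoid}
For every open set $\VV$ there is a $c>0$ with the following property. Let
$n_j=n_0+j\Lambda$, with integers $n_0\ge r$ and $\Lambda\ge1$, and let
$M\ge1$ satisfy $M^2\theta^\Lambda\le c$. For each $j\ge0$, let $Z_j$ be a
set of null flows of order $n_{j+1}$ with integer values. Assume that
\begin{enumerate}
\item[\rm(i)] each $z\in Z_j$ satisfies $\|z\|\le M$ and $z|_{n_j}\ne0$, and
also $z|_{n_{j-1}}=0$ if $j\ge1$,
\item[\rm(ii)] for each $w\in A^{n_j}$, at most $M$ flows $z\in Z_j$ have
$z(w)\ne0$.
\end{enumerate}
Then there is an open set $\VV'\subset\VV$ such that no element of
$\bigcup_jZ_j$ is a flow on a $\VV'$-support.
\end{lemma}

\begin{proof}
Choose $f\in\VV$ and $\tau$, and then $c$ with
$c\,(K+\tau/(1-\theta))\le\tau/4$. We define a
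perturbation~\eqref{eqPerturb} in which only the orders $n_j$ occur. Let
$f_j$ be the sum of $f$ and of the terms of order at most $n_j$, with
$f_{-1}=f$. For $z\in Z_j$,
\[
f_j(z)=f_{j-1}(z)+\tau\theta^{n_j}\sum_{w\in A^{n_j}}c_{n_j}(w)z(w).
\]
Given $f_{j-1}$, we choose the numbers $c_{n_j}(w)$ one after the other so
that $|f_j(z)|\ge\tau\theta^{n_j}/(2M)$ for all $z\in Z_j$. The condition
for $z$ is enforced when we reach the last word $w$ with $z(w)\ne0$. Since
$|z(w)|\ge1$, it excludes an interval of length at most $1/M$ for
$c_{n_j}(w)$. By (ii), the excluded intervals do not cover $[-1,1]$.

Let $f'\in\VV$ be the sum of $f$ and of the whole perturbation. For
$z\in Z_j$, the choice of $c$ gives
\[
|f'(z)|\ge\frac{\tau\theta^{n_j}}{2M}-\frac{M\tau\theta^{n_{j+1}}}{1-\theta}
\ge\frac{\tau\theta^{n_j}}{4M}+KM\theta^{n_{j+1}} .
\]
Let $h\in\LL$. We have $|h(z)|\le M\|h\|$ if $j=0$. If $j\ge1$, then
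$|h(z)|\le M\|h\|\theta^{n_j-\Lambda}$, by (i) and~\eqref{eqTrunc}. Hence
there is a neighborhood $\VV'\subset\VV$ of $f'$, independent of $j$, such
that $|g(z)|>K\theta^{n_{j+1}}\|z\|$ for all $g\in\VV'$ and $z\in Z_j$. If
$z$ were a flow on the support of a ground state of $g$, this would
contradict~\eqref{eqK} for $z$ or for $-z$.
\end{proof}

\begin{proposition}\label{propositionNoRectangle}
There are an open set $\VV_2$ and integers $D,n_0$ such that no
$\VV_2$-support has a rectangle of depth $D$ at a word of length at least
$n_0$.
\end{proposition}

\begin{proof}
Take $\lambda>0$ with $16\lambda<\log(1/\theta)$, and let $\VV_1$ be given by
Proposition~\ref{propositionEntropy}. Let $\Lambda$ be large, and set
$D=2\Lambda$ and $n_j=r+j\Lambda$.

Let $j\ge1$, and let $w$ be a word with $n_{j-1}\le|w|+1<n_j$. Let
$x,x',y,y'\in U(\VV_1)\cap A^D$, where $x,x'$ end with letters $a\ne a'$ and
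$y,y'$ begin with letters $b\ne b'$. For $m\le n_{j+1}$, set
\[
z_m=\langle xwy\rangle_m-\langle xwy'\rangle_m
-\langle x'wy\rangle_m+\langle x'wy'\rangle_m .
\]
We have $m-1\le|w|+D$. So the initial vertex of each of the four paths
depends only on its left context, and the final vertex only on its right
context. Thus $z_m$ is a flow.

The occurrences which do not meet both contexts cancel in this sum. It
follows that $z=z_{n_{j+1}}$ satisfies $z|_m=z_m$, that $\|z\|\le8\Lambda$,
and that $z_m=0$ for $m\le|w|+1$. On the other hand $z(awb)=1$. Hence $z$ is
null, $z|_{n_{j-1}}=0$ and $z|_{n_j}\ne0$.

Let $Z_j$ be the set of all these flows, and let $Z_0$ be empty. If
$u\in A^{n_j}$ and $z(u)\ne0$, then $w$ is a factor of $u$ with
$|u|-|w|\le\Lambda+1$. Given $u$, there are at most $(\Lambda+2)^2$ choices
for $w$ and $e^{4\lambda D}$ choices for the four contexts. Conditions (i)
and (ii) of Lemma~\ref{lemmaAvoid} therefore hold with
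$M=8(\Lambda+2)^2e^{8\lambda\Lambda}$. Since $M^2\theta^\Lambda$ tends to
$0$, the lemma applies to $\VV_1$ for large $\Lambda$ and gives an open set
$\VV_2\subset\VV_1$. A rectangle of depth $D$ in a $\VV_2$-support $S$, at a
word of length at least $n_0$, would give a flow on $S$ belonging to some
$Z_j$.
\end{proof}

By Theorem~\ref{theoremRectangle}, all $\VV_2$-supports are eventually
dendric. They have at most $Q$ left-special and $Q$ right-special words of
each length, with the same $Q$.

\subsubsection{Removing null flows}

Set $U=U(\VV_2)$. From now on, implied constants depend only on $A$, $W$ and
$Q$. The next lemma is a form of a known compression bound for words of
linear complexity (see~\cite{KNP}). We include its proof.

\begin{lemma}\label{lemmaCount}
For $t\ge2$, the set $U$ has $\exp(O(\log^2t))$ words of length at most $t$.
\end{lemma}

\begin{proof}
Since words of $U$ can be extended, it is enough to count the words $u\in U$
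whose length $t$ is a power of $2$. By~\eqref{eqGrowth}, such a word has
$O(n)$ factors of each length $n\ge1$.

For each $i$, cut $u$ into blocks of length $2^i$. Call a block \emph{new}
if it is the leftmost occurrence in $u$ of the corresponding word. Consider
a new block other than the first and the last. The $2^i$ factors of length
$2^{i+1}$ which start in the preceding block contain it, and so are also
leftmost occurrences. All the factors obtained in this way are distinct.
Hence there are $O(1)$ new blocks for each $i$.

The word $u$ itself is a new block. For each half of each new block, record
either that it is new or the position of an earlier occurrence. For each new
block of length $1$, record its letter. These $O(\log t)$ data, each with
$O(t)$ possible values, allow one to recover $u$ from left to right.
\end{proof}

Let $S$ be a $\VV_2$-support, let $N\ge r$, and let $H$ be a set of $t\ge1$
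edges of $\Gamma_N(S)$. A null flow on $H$ is called \emph{elementary} if it
has the form $\sum_is_i\langle u_i\rangle_N$ with at most $2Q(d+1)$ terms,
where each $u_i$ is spelled by a directed path in $H$ with at least one and
at most $t$ edges, and each $s_i$ is an integer with $|s_i|\le d!\,t^d$.

\begin{lemma}\label{lemmaElementary}
The null flows on $H$ are spanned by the elementary ones.
\end{lemma}

\begin{proof}
The flows on $H$ are spanned by its simple undirected cycles. Such a cycle
changes direction only at special vertices, so it is a signed sum of at most
$2Q$ directed paths. Its image under $\pi$ is an integer vector in
$[-t,t]^d$. By Cramer's rule, the linear relations between such vectors are
spanned by relations involving at most $d+1$ of them, with integer
coefficients bounded by $d!\,t^d$.
\end{proof}

\begin{proposition}\label{propositionRigid}
There are an open set $\VV_3\subset\VV_2$ and an increasing sequence
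$(n_j)_{j\ge0}$ such that every null flow $z$ of order $n_{j+1}$ on a
$\VV_3$-support satisfies $z|_{n_j}=0$.
\end{proposition}

\begin{proof}
We choose new parameters. Let $\Lambda$ be large, and set
\[
T=4Q\Card(A)\Lambda,\qquad n_j=4T+r+j\Lambda .
\]

Let $Z_0$ consist of the elementary flows $z$ on the whole graph
$\Gamma_{n_1}(S)$ such that $z|_{n_0}\ne0$, for all $\VV_2$-supports $S$.
These graphs have $O(n_1)=O(\Lambda)$ edges. Thus each word $u_i$ is a
product of $O(1)$ words of $U$ of length at most $n_1$. By
Lemma~\ref{lemmaCount}, $\Card(Z_0)\le\exp(O(\log^2\Lambda))$.

Let now $j\ge1$, $m=n_{j-1}$ and $N=n_{j+1}$, and let $S$ be a
$\VV_2$-support. Call an edge of $\Gamma_N(S)$ \emph{ambiguous} if another
edge has the same prefix of length $m$. By~\eqref{eqGrowth}, there are at
most $2(p_S(N)-p_S(m))\le T$ ambiguous edges. Say that two of them are
\emph{neighbors} if they share a vertex or have the same prefix of length
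$m$. Call \emph{clusters} the connected components of this relation. Let
$Z_j$ consist of the elementary flows $z$ on clusters, for all
$\VV_2$-supports, such that $z|_m=0$ and $z|_{n_j}\ne0$.

Fix $w\in A^{n_j}$, and let us count the flows $z\in Z_j$ with $z(w)\ne0$.
Let $v$ be obtained from $w_{[m]}$ by erasing $T$ letters at each end. If
$u,u'$ are neighbors, then $u_{[m]}$ without its first and last letters is a
factor of $u'_{[m]}$. The cluster carrying $z$ has at most $T$ edges, and
one of them begins with $w$. Hence $v$ is a factor of all its edges. Each
word $u_i$ in the expression of $z$ is therefore of the form $xvy$, with
\[
|x|+|y|\le(N+T)-(m-2T)\le4T .
\]
Since $4T\le N$, the words $x,y$ are in $U$. By Lemma~\ref{lemmaCount},
there are $\exp(O(\log^2\Lambda))$ possibilities for $z$, uniformly in $j$
and $w$.

The norms of all these flows are bounded by a polynomial in $\Lambda$. So
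conditions (i) and (ii) of Lemma~\ref{lemmaAvoid} hold with
$M=\exp(O(\log^2\Lambda))$. For large $\Lambda$, this lemma applies to
$\VV_2$ and gives an open set $\VV_3$.

Let $S$ be a $\VV_3$-support. We prove the statement by induction on $j$.
For $j=0$, every elementary flow on $\Gamma_{n_1}(S)$ vanishes at order
$n_0$, since it is not in $Z_0$. We conclude by Lemma~\ref{lemmaElementary}.

Let $j\ge1$, with $m,N$ as above. By the induction hypothesis, every null
flow $z$ of order $N$ on $S$ satisfies $z|_m=0$. Thus $z$ is carried by the
ambiguous edges. By the definition of neighbors, its restriction to each
cluster is a flow which vanishes at order $m$, and so is null. By
Lemma~\ref{lemmaElementary}, $z$ is a linear combination of elementary flows
on clusters. Each of them vanishes at order $m$, again by the induction
hypothesis, and is not in $Z_j$. So each of them vanishes at order $n_j$,
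and $z|_{n_j}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremMain}]
Let $\VV$ be an open ball contained in $\VV_3$. We show that it has
properties (i) and (ii). Since $\VV_0$ was arbitrary, the union
$\mathcal O_W$ of the balls with these properties is then open and dense.

Let $\nu$ be admissible, let $g\in\VV$, and let $\mu,\mu'$ be ground states
of $g$ with frequency vector $\nu$. Then $(\mu+\mu')/2$ is also a ground
state, and $(\mu-\mu')|_{n_{j+1}}$ is a null flow on its support. By
Proposition~\ref{propositionRigid}, $\mu$ and $\mu'$ agree at order $n_j$
for every $j$. So the ground state is unique. We denote it by $\mu_g$.

By uniqueness and compactness, $\mu_g$ depends continuously on $g$ for the
weak topology. If the supports of $\mu_g$ and $\mu_{g'}$ have the same words
of length $n_{j+1}$, then $\mu_g|_{n_j}=\mu_{g'}|_{n_j}$, by
Proposition~\ref{propositionRigid} again. Thus the continuous map
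$g\mapsto\mu_g|_{n_j}$ takes finitely many values. Since $\VV$ is connected,
it is constant. This proves (i).

The support $S$ of $\mu_g$ is eventually dendric, by
Proposition~\ref{propositionNoRectangle} and
Theorem~\ref{theoremRectangle}. For large $j$, the map $z\mapsto z|_{n_j}$
is therefore injective on the flows of order $n_{j+1}$ on $S$. By
Proposition~\ref{propositionRigid}, the map $\pi$ is also injective on them.
Its coordinates indexed by $W\setminus S$ vanish on these flows. Hence the
rank of $S$ is at most $1+\Card(W\cap S)\le k+1$, which proves (ii).
\end{proof}

\end{document}
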